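\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\E{\mathbf E}
\newcommand\Cov{\mathbf{Cov}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\diam{\operatorname{diam}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\p{\partial}
\newcommand\CF{\mathcal F}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The optimal error in the four moment theorem]{Random matrices: The optimal error term in the four moment theorem for non-Hermitian matrices}
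\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao and Vu showed that the local correlation functions of two non-Hermitian random matrices with independent entries differ by $O(n^{-c})$, for a small $c>0$, under a four moment matching hypothesis. We determine the true size of this error. If the entries match each other to order $r\ge2$, and match the gaussian to second order, then the error is $O(n^{-\lfloor r/2\rfloor})$, and this order is attained for every $r$. Thus the four moment theorem holds with $c=2$ and with no larger exponent, and two moments already give $c=1$. The bound holds for real and for complex matrices, uniformly over the whole plane, including the edge and the real axis. The entries may be discrete and need not be identically distributed, and the test functions may vary on any polynomial scale.
\end{abstract}
\maketitle

\section{Introduction}

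Let $M_n=(\xi_{ij})$ be a random $n\times n$ matrix over $\F$, where $\F=\R$ (written $\beta=1$) or $\F=\C$ (written $\beta=2$). Put $\Omega=\C^k$ in the complex case and $\Omega=\R^k\times\C_+^l$ in the real case, with $\C_+$ the open upper half-plane. The \emph{correlation measure} $\rho_n$ on $\Omega$ is defined by
\begin{equation}\label{corr}
\int_\Omega f\,d\rho_n=\E\sum f(\la_{i_1}(M_n),\la_{i_2}(M_n),\dots),
\end{equation}
where the sum is over tuples of distinct indices whose eigenvalues form a point of $\Omega$. In this normalisation the eigenvalues fill the disk of radius $\sqrt n$ with spacing of order one. For gaussian entries the density of $\rho_n$ is an explicit determinant \cite{Gin} or Pfaffian \cite{BoS,FN,SW}.

\begin{definition}[Admissible matrices]
We call $M_n$ \emph{admissible} if its entries are independent, $\E\xi_{ij}=0$, $\E|\xi_{ij}|^2=1$, and $\E|\xi_{ij}|^p\le C_p$ for all $p$, with $C_p$ independent of $n,i,j$. For $\beta=2$ we also require $\E\xi_{ij}^2=0$. Two such matrices \emph{match to order $r$} if they have the same moments $\E\xi_{ij}^a\overline{\xi_{ij}}^{\,b}$ for all $i,j$ and $a+b\le r$.
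\end{definition}

The four moment theorem of Tao and Vu \cite[Theorems 2 and 12]{TV} says that \eqref{corr} changes by $O(n^{-c})$ when $M_n$ is replaced by a matrix matching it to fourth order. There $c>0$ is a small constant, and $f$ is smooth and supported in a window of bounded size, anywhere within distance $O(\sqrt n)$ of the origin. The entries are assumed to have stretched exponential tails and independent real and imaginary parts, and to match the gaussian to third order. In the real case they must match the gaussian to fourth order, and $n$ must be even. It is remarked in \cite[Section 8]{TV} that the method does not appear to make $c$ large, however many moments are matched.

Universality under two moments was later proved for iid entries by Cipolloni, Erd\H os and Schr\"oder \cite{CES1} at the edge, by Maltsev and Osman \cite{MO} in the bulk of complex matrices, and by Osman \cite{O1} and Dubova and Yang \cite{DY} in the bulk of real matrices. See \cite{O2} for sparse matrices and \cite{CEK} for slowly growing windows. These results treat the bulk and the edge separately and do not identify the order of the error. Our main result does so.

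\begin{theorem}[Sharp moment comparison]\label{main}
Fix $r\ge2$, $k,l$ and $A>0$. Let $M_n,\tilde M_n$ be admissible matrices over the same field that match to order $r$, with correlation measures $\rho_n,\tilde\rho_n$. Let $f:\Omega\to\C$ have supremum norm and Lipschitz constant at most $n^A$. Then
\[
\Big|\int_\Omega f\,d\rho_n-\int_\Omega f\,d\tilde\rho_n\Big|\le Cn^{-\lfloor r/2\rfloor}\|f\|_{L^1(\Omega)}+Cn^{-A},
\]
where $C$ depends only on $r,k,l,A$ and the $C_p$.
\end{theorem}

\begin{theorem}[Optimality]\label{opt}
Let $q\ge1$ and $\beta\in\{1,2\}$. There is an admissible iid ensemble $M_n$, with subgaussian entries having independent real and imaginary parts, that matches the gaussian ensemble $\tilde M_n$ to order $2q+1$ and has the following property. For all large $n$ there is a function $f_n$, supported in a unit disk centred in $\{|z|\le5\sqrt n\}$ and with each derivative bounded independently of $n$, such that
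\[
\Big|\E\sum_if_n(\la_i(M_n))-\E\sum_if_n(\la_i(\tilde M_n))\Big|\ge cn^{-q}
\]
for a fixed $c>0$.
\end{theorem}

\begin{corollary}
Theorems 2 and 12 of \cite{TV} hold with $c=2$ and fail for every $c>2$. If the matrices are only assumed admissible, their conclusions hold with $c=1$, for all $n$, and fail for every $c>1$.
\end{corollary}

\begin{remark}
Theorem \ref{main} says that the densities of $\rho_n$ and $\tilde\rho_n$, once smoothed at an arbitrarily small polynomial scale, are uniformly within $O(n^{-\lfloor r/2\rfloor})$ of each other. Some smoothing is necessary, since the theorem covers random sign matrices. The case $q=1$ of Theorem \ref{opt} also follows from the fourth cumulant term in the mean of linear statistics, found in \cite{CES2,CES3}. We do not try to minimise the number of finite moments.
\end{remark}

\section{Key ideas and a sketch of the proof}

Write $X=M_n/\sqrt n$, and let $G$ be the gaussian matrix with the same normalisation. Let $F(X)$ be the sum in \eqref{corr}. We write $\p_{ij},\bar\p_{ij}$ for the derivatives in $X_{ij},\bar X_{ij}$, with $\bar\p_{ij}=\p_{ij}$ if $\beta=1$, and $\p^\alpha$ for a monomial in them. As $F$ is not smooth, derivatives are taken in the sense of distributions. The \emph{graph} of $\p^\alpha$ has an edge $\{i,j\}$ for each factor $\p_{ij}$ or $\bar\p_{ij}$. It has no isolated vertices, and loops count twice towards degrees.

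\subsection{Key propositions}
Consider the formal power series
\[
K_{ij}=\log\E\exp(X_{ij}\p_{ij}+\bar X_{ij}\bar\p_{ij}),
\]
with the second summand omitted if $\beta=1$. Let $L_p$ be the part of degree $p$ of $\sum_{i,j}K_{ij}$, and let $\mathcal L_d$ be the part of degree $d$ of $\exp(\sum_{p\ge3}L_p)$. The first step reduces the problem to gaussian integrals, in the manner of the classical Edgeworth expansion \cite{BR}.

\begin{proposition}[Reduction to the gaussian ensemble]\label{edge}
For fixed $k,l,A$ there is a fixed $J$ such that, for $M_n$ and $f$ as in Theorem \ref{main},
\[
\E F(X)=\sum_{d<J}\E(\mathcal L_dF)(G)+O(n^{-A}).
\]
\end{proposition}

Counting terms in this formula gives only $O(n^{1-\lfloor r/2\rfloor})$, which for $r=2$ says nothing. The exponent in Theorem \ref{main} comes from the following cancellations.

\begin{proposition}[Gaussian estimates]\label{gauss}
For a monomial of fixed degree $|\alpha|\ge1$,
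\[
\E(\p^\alpha F)(G)=O(n^{-1/2}\|f\|_{L^1}).
\]
If $|\alpha|\ge3$ and no index occurs both as a row index and as a column index, then the bound improves to $O(n^{-1}\|f\|_{L^1})$.
\end{proposition}

The second bound is delicate at the edge. There a change of $O(1/n)$ in the radius of the spectrum of $G$ would already have an effect of order $n^{-1/2}$. We show that the relevant perturbations do not move the edge. Real matrices need a further cancellation near $\pm\sqrt n$, where the Pfaffian kernel decays too slowly to be estimated in absolute value.

For Proposition \ref{edge} we mark $k$ eigenvalues together with their invariant subspace. This subspace is delocalised and has no arithmetic structure, so a bounded number of rows suffices to smooth $F$, even when the entries are discrete. This bounds every expected derivative by $n^{k+o(1)}$. Identities coming from conjugation invariance then gain a power of $n$ for \emph{each component} of the graph of the derivative. At high order these gains overcome the loss $n^k$.

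Several ingredients come from earlier work. The partial Schur decomposition \cite{Ed,EKS} was applied to universality in \cite{MO,O1}, and the signs attached to real eigenvalues are the spin variables of \cite{TZ,O1}. The radial Laplacian is Harish-Chandra's \cite{HC}. The net argument follows \cite{RV1,LTV}; for single eigenvectors compare \cite{LO,RV2}. A second order extrapolation in the size of the gaussian component appears in \cite{CEK}. For Hermitian matrices, universality is derived from integration by parts identities in \cite{BH}.

\section{Notation}

We write $a\ll b$ or $a=O(b)$ if $|a|\le Cb$ with $C$ fixed, that is, independent of $n$. Between positive matrices this refers to the order of quadratic forms. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every fixed $A$, and an event has \emph{overwhelming probability} if its complement has negligible probability. We write $a\prec b$ if $a\ll n^\eps b$ for every fixed $\eps>0$, with overwhelming probability when $a,b$ are random. Polynomials have fixed degree unless stated otherwise. Joint cumulants are denoted by $\kappa$, and $c>0$ is a constant that may decrease from line to line.

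We use the following known facts about admissible matrices. First, $\|X\|\le3$ with overwhelming probability, by truncation and the moment method. Second, for independent parts $x,x'$ of rows or columns of $X$ and deterministic $Q$,
\begin{equation}\label{quad}
|x^*Qx-n^{-1}\tr Q|+|x^*Qx'|\prec n^{-1}\|Q\|_{\rm HS};
\end{equation}
see \cite[Lemma B.26]{BS}. Third, if the entries have densities bounded by $n^{O(1)}$, then the local circular law \cite{AEK} gives, uniformly in $z$ and $\eta$,
\begin{equation}\label{local}
\#\{i:|\la_i(X)-z|\le\eta\}\prec1+n\eta^2.
\end{equation}

\section{From the key propositions to the main theorem}\label{count}

A \emph{bundle of order $p$} is an operator $n^{-p/2}\sum_{i,j}c_{ij}\p_{ij}^a\bar\p_{ij}^{p-a}$ with $c_{ij}=O(1)$. Put $q=\lfloor r/2\rfloor$. The two ensembles have the same $L_p$ for $p\le r$. Hence $\mathcal L_d-\tilde{\mathcal L}_d$ is a sum of $O(1)$ products of bundles of order at least $3$, each product containing a distinguished bundle of order $p\ge r+1$.

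Expand such a product and group the monomials by the coincidences among their indices. The coefficients in a group with $v$ vertices have total size
\begin{equation}\label{weight}
\ll n^{v-|\alpha|/2}=\prod_{\text{vertices }i}n^{(4-\deg i)/4}.
\end{equation}
Conjugation by diagonal sign matrices shows that $\E\p^\alpha F(G)=0$ unless all degrees are even. We may therefore assume that they are even and at least $4$.

If the distinguished bundle lies on a loop, its vertex has degree at least $4q+2$, and \eqref{weight} is at most $n^{1/2-q}$. Otherwise both its endpoints have degree at least $2q+2$, so \eqref{weight} either equals $n^{1-q}$ or is at most $n^{1/2-q}$. Groups of weight at most $n^{1/2-q}$ contribute $O(n^{-q}\|f\|_{L^1})$, by the first part of Proposition \ref{gauss}.

In a group of weight $n^{1-q}$, the two endpoints have degree $2q+2<p+3$ and all other vertices have degree $4$. So the bundles lie on disjoint pairs of distinct indices, and the second part of Proposition \ref{gauss} applies. With Proposition \ref{edge} this proves Theorem \ref{main}.

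\section{Marked eigenvalues and an a priori bound}\label{marked}

In Sections \ref{marked}--\ref{edge-sec}, $k$ is the number of marked eigenvalues, counting conjugates. If $\beta=2$, let $\la=(\la_1,\dots,\la_k)$ range over $\C^k$. If $\beta=1$, it ranges over $\R^{k_1}\times\C_+^{k_2}$ with $k_1+2k_2=k$, and a point $a+iy$ of $\C_+$ supplies the two coordinates $a\pm iy$. Let $T(\la,\omega)$ be block upper triangular with these eigenvalues. Its diagonal blocks are scalars, except that a conjugate pair has the block
\[
\begin{pmatrix}a+g_1&g_2+b\\ g_2-b&a-g_1\end{pmatrix},\qquad g\in\R^2,\quad b=\pm\sqrt{y^2+|g|^2}.
\]
The parameter $\omega$ consists of the entries above the blocks, with Lebesgue measure, and the pairs $(g,\pm)$, with the conjugation invariant measure $dg/|b|$.

For a matrix $D$ of size $n-k$, let $\Delta(\la,D)$ be $\prod_{i<j}(\la_i-\la_j)\prod_i\det(\la_i-D)$ if $\beta=1$, and the squared modulus of this product if $\beta=2$. Define distributions on $\F^{n\times n}$ by
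\begin{equation}\label{Fdef}
\langle F_{\la,\sigma},\varphi\rangle=c_n\int\Delta(\la+\sigma,D)\,
\varphi\left(U\begin{pmatrix}T(\la,\omega)&W\\0&D\end{pmatrix}U^*\right)dU\,d\omega\,dW\,dD.
\end{equation}
Here $U=(V,V_\perp)$ is Haar orthogonal or unitary, and $V$ has $k$ columns.

The Jacobian of the partial Schur decomposition is a constant times $|\Delta(\la,D)|$ \cite{Ed,EKS,MO,O1}. So we may choose $c_n$ such that, with $|\Delta(\la,D)|$ in place of $\Delta(\la+\sigma,D)$, the right side of \eqref{Fdef} is the correlation function of a matrix with density $\varphi$. We call the resulting positive measure on $(\la,U,\omega,W,D)$ the \emph{marked measure}. Its mass is at most $n^k\|\varphi\|_{L^1}$.

The measure $d\omega\,dW\,dD$ transforms under the block triangular group by its modular character. Its average over $U$ is therefore invariant under the full group, and so $F_{\la,\sigma}$ is invariant under conjugation by $GL_n(\F)$.

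Put $\varrho=n^{-9/10}$. Let $\CF$ consist of the linear combinations, with bounded coefficients, of the families
\[
\pi(\la)\,(\varrho\p_\la)^\gamma(n^{-1}\p_\sigma)^\delta F_{\la,\sigma}\big|_{\sigma=0}.
\]
Here $\pi$ is a fixed monomial and $\gamma,\delta$ are fixed multi-indices, all in the real coordinates. For a family $F=(F_\la)$ and a random matrix $X$ with smooth density, write
\[
\|F\|=\int_{\max|\la_i|\le4}|\E F_\la(X)|\,d\la.
\]
We take $X=X'+\sqrt t\,G$, where $X'$ has independent entries, is independent of $G$, and is such that $\sqrt nX$ is admissible. We also allow $O(1)$ entries of $X'$ to be \emph{frozen} at deterministic values of size at most $n^{-1/2+o(1)}$.

\begin{proposition}[A priori bound]\label{apriori}
For a monomial of fixed degree we have $\|\p^\alpha F\|\prec n^k$ in each of the following cases:
\begin{itemize}
\item[(i)] $F=F_{\la,0}$ and $t\ge n^{-B}$ for some fixed $B$;
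\item[(ii)] $F\in\CF$ and $t\ge n^{-1/10}$.
\end{itemize}
\end{proposition}

Let $\phi_{ij}(u)=\E\exp(\sqrt{-1}\,\Re(u\sqrt nX_{ij}))$. A \emph{frame} is a matrix $V\in\F^{n\times k}$ with orthonormal columns; its rows are denoted $V_j$. Call it \emph{good} if $\max_j|V_j|\le n^{-1/2+\eps}$ and
\begin{equation}\label{unstr}
\sum_j\big(1-|\phi_{ij}(V_j\theta)|^2\big)>n^\eps\quad\text{for all $i$ and all $\theta\in\F^k$ with }n^\eps\le|\theta|\le n^B.
\end{equation}
The next statement is proved in Appendix \ref{appA}. It allows $t=0$.

\begin{proposition}[Invariant subspaces]\label{good}
Fix $k$, $B\ge1$ and a sufficiently small $\eps>0$. There is a fixed $C$ such that, with overwhelming probability, every frame with $\|XV-VT\|\le n^{-C}$ for some $T$ is good.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{apriori}]
We prove the bound $n^{k+O(\eps)}$ for all small $\eps$.

\emph{Step 1: a crude bound.} Let $\pi$ be a polynomial of degree $O(n)$ and let $\phi$ be a smooth function of $T$. Let $\eta=n^{-C}$, and let $\phi^*(T)$ be the maximum of the derivatives of $\phi$, up to a large fixed order, within distance $O(\eta)$ of $T$. Then
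\begin{equation}\label{crude}
\int\Big|\p_\la^\gamma\p_\sigma^\delta\Big(\pi(\la+\sigma)\int\phi(T)\,d\omega\Big)\Big|_{\sigma=0}d\la\le n^{O(1)}\iint|\pi(\la)|\,\phi^*(T)\,d\omega\,d\la.
\end{equation}
Indeed, the Markov and Nikolskii inequalities bound the derivatives of $\pi$ by $n^{O(1)}$ times the mean of $|\pi|$ on an adjacent cube of side $\eta$. A $2\times2$ block and the density $1/|b|$ are smooth in $y$ at scale $\eta$ wherever $|b|\gg\eta$. For $y\ll\eta$, the part $|g|<\eta$ of the integral has measure comparable to $\eta$ and equals
\begin{equation}\label{vertex}
\sum_\pm\int_y^{\sqrt{y^2+\eta^2}}\int_0^{2\pi}\phi\big(\pm b,\ g=\sqrt{b^2-y^2}\,(\cos\theta,\sin\theta)\big)\,d\theta\,db.
\end{equation}
This too is smooth in $y$, because a circular mean is a smooth function of the squared radius.

Apply \eqref{crude} with $C$ large to the gaussian density of $X$ given $X'$, or to one of its derivatives. Then $\phi^*$ is at most $n^{O(1)}e^{\|G\|}$ times that density. By Cauchy--Schwarz we may thus discard any set of $(U,W,D,X')$ of negligible marked measure, and likewise the set where a component of $\omega$ exceeds a large constant. From now on $V$ is good and $\omega$ is bounded.

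\emph{Step 2: making a few rows gaussian.} Let $I$ be the set of rows that occur in $\alpha$ or contain a frozen entry. Let $\varphi_I$ be their joint density, and let $\gamma_I$ be the density of the same rows of $G$. Let $\mathcal E(\p)$ be the Taylor polynomial of degree $p_0$ of the ratio of their formal moment generating functions. As $|I|=O(1)$, the coefficients of $\mathcal E$ of degree $p$ have total size $O(n^{-p/6})$. Put $e=\p^\alpha(\varphi_I-\mathcal E(-\p)\gamma_I)$.

Consider the Fourier transform of $e$ at the frequencies $(\sqrt nV\theta_i)_{i\in I}$. If all $|\theta_i|\le n^\eps$, each coordinate of the frequency is at most $n^{2\eps}$. Taylor expansion of the $\log\phi_{ij}$ then shows that $\hat e$ and its derivatives of any given order are $O(n^{C-p_0/10})$, with $C$ independent of $p_0$. If some $|\theta_i|>n^\eps$, they are negligible, also after integration in $\theta$. For $\varphi_I$ this follows from \eqref{unstr} up to $n^B$ and from the gaussian component beyond, since differentiation affects only $O(1)$ factors $\phi_{ij}$. By Fourier inversion, for each monomial $m$ of bounded degree, the function
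\[
e_m(T)=\int_{xV=V_IT}m(xV_\perp)\,e(x)\,dx
\]
and its derivatives are $O(n^{C-p_0/10})$.

The variables $xV_\perp$ enter $D$ through a matrix of rank at most $|I|$, so $\Delta$ is a polynomial of bounded degree in them. Write $\Delta=\sum_m\pi_m(\la)m$, a sum of $n^{O(1)}$ terms, and apply \eqref{crude} to each term. By equivalence of norms for polynomials of bounded degree in gaussian variables, $|\pi_m|$ is at most $n^{O(1)}$ times the mean of $|\Delta|$ when $xV_\perp$ has standard gaussian entries. Since $T$ is bounded, the result is controlled by the marked measure of a matrix whose rows in $I$ have standard gaussian entries. Hence $e$ contributes $O(n^{C-p_0/10})$, with a new $C$ independent of $p_0$.

Choose $p_0$ large. It remains to treat, for arbitrary $\alpha$ supported in the rows $I$, the case in which these rows have density $\gamma_I$.

\emph{Step 3: derivatives in the entries.} We view $\p^\alpha$ as a derivative in a shift $X+Z$, where $Z$ is supported on the $O(1)$ entries occurring in $\alpha$. After translating $xV_\perp$, the shift enters \eqref{Fdef} only through
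\[
\exp\big(-\tfrac{\beta n}2\|V_IT-Z_IV\|_{\rm HS}^2\big)\ \Delta(\la+\sigma,D+V_\perp^*ZV_\perp).
\]
The second factor has bounded degree in $Z$. By interpolation, its derivatives at $0$ are combinations, with coefficients $n^{O(\eps)}$, of its values at $O(1)$ deterministic points $Z_j=O(n^{-2\eps})$. Let $w(V,T)$ be a derivative of the first factor at $0$, divided by the value of that factor at $Z_j$. It is entire in the real coordinates of $T$. By delocalisation it is at most $n^{O(\eps)}$ for bounded complex values of these coordinates.

Translating back, we have reduced to $\alpha=0$, for the matrices $X+Z_j$, with an additional weight $w$. In case (i) the mass bound for the marked measure finishes the proof.

\emph{Step 4: derivatives in $\la$ and $\sigma$.} First, \eqref{local} holds for $X+Z_j$. Indeed, $\det(X-z)$ is a polynomial in the $O(1)$ gaussian entries being shifted. By the Carbery--Wright small ball inequality \cite{CW}, the logarithm of its modulus, with or without the shift, is within $O(\log n)$ of the logarithm of its coefficient norm, in every $L^p$. Integration against the Laplacian of a bump function transfers \eqref{local}. By Step 1 we may assume that $D$ obeys \eqref{local} with a factor $n^\eps$. We condition on $X'$, which now includes $Z_j$ and may be assumed to have bounded norm.

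Fix $U,W,D$ and a point $\la^0$, and let $\mathcal C$ be the real cube of radius $\varrho$ about $\la^0$. In $\det(\la_i-D)$, separate the eigenvalues within $n^{-1/2}$ of $\la_i^0$, and expand the logarithms of the other factors. By \eqref{local}, the sums of their inverse distances and inverse squared distances are at most $n^{1+O(\eps)}$. Therefore
\[
\Delta(\la,D)=P(\la)\exp\big(\mu_0(\la-\la^0)+O(1)\big).
\]
Here $P$ is a polynomial of degree $d\le n^{O(\eps)}$, $\mu_0$ is a real linear form of size at most $n^{1+O(\eps)}$, and the error is analytic within complex distance $O(\varrho)$ of $\la^0$.

The density depends on $T$ through $\exp(-\|T-T^0\|_{\rm HS}^2/\eta^2)$, where now $\eta^2=2t/(\beta n)$ and $T^0=O(1)$. Freeze $\omega$, and suppose first that each $2\times2$ block has $|g|\ge\eta$ or $y^0\ge\eta$. Then $\p_y^2T=O(1/\eta)$, so the exponent is affine in $\la$ up to an analytic error $O(\varrho^2/\eta^3)=o(1)$.

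Thus the integrand is a constant times $P(\la+\sigma)e^{\mu_0(\sigma)+\mu(\la-\la^0)}$, with $\mu$ real and linear, times an analytic function of size at most $n^{O(\eps)}$. On $\mathcal C$ the marked density is $\gg$ the same constant times $|P|e^{\mu(\la-\la^0)}$. (If $\mathcal C$ crosses $y=0$, extend the marked density evenly; $|\Delta|$ and $b$ are even in $y$.) For fixed $a,j$ we have
\[
(1+\varrho|\mu|)^a\varrho^j|\nabla^jP(\la^0)|\ll\frac{(d+1)^{O(1)}}{|\mathcal C|}\int_{\mathcal C}|P|e^{\mu(\la-\la^0)}\,d\la.
\]
If $\varrho|\mu|\le C(d+1)$, this is the Markov--Nikolskii inequality on the cube of radius $\min(\varrho,1/|\mu|)$. Otherwise use a subcube of comparable size on which $\mu(\la-\la^0)\ge c\varrho|\mu|$; extrapolating $P$ from it costs only $e^{O(d)}$. So each normalised derivative of the integrand is at most $n^{O(\eps)}$ times the mean of the marked density over $\mathcal C$.

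Finally, suppose a block has $y^0<\eta$ and $|g|<\eta$. We then integrate over this $g$ first, using \eqref{vertex}. If the traceless part of that block of $T^0$ has norm $R\eta$, the result is analytic for $|y-y^0|\ll\varrho$ and is $O(\eta e^{-R^2+CR})$. The cone $|b|=|g|$ passes within $R\eta/\sqrt2$ of this traceless part. Hence, for $0<y\le2\eta$, the positive integral over all $g$ is $\gg\eta e^{-R^2/2-CR}$. This dominates the previous bound, so the same argument applies. Integration over the frozen variables and $\la^0$ proves (ii).
\end{proof}

\section{Identities from conjugation invariance}

In this section $X$ has no frozen entries, and we are in case (i) or (ii) of Proposition \ref{apriori}.

\subsection{Removing factors of $X$}
For a polynomial $\Psi$, a factor $X_{ij}^m$ in $\E X_{ij}^m\Psi(X)$ may be replaced exactly by the operator $e^{-K_{ij}}(e^{K_{ij}})^{(m)}$ acting on $\Psi$. The superscript denotes differentiation in the symbol $\p_{ij}$. In particular,
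\begin{equation}\label{rule}
X_{ij}\ \longmapsto\ n^{-1}\bar\p_{ij}+\text{monomials in $\p_{ij},\bar\p_{ij}$ with coefficients }O(n^{-3/2}).
\end{equation}
For any $m\ge1$ the coefficients are $O(n^{-1})$, and those involving a cumulant of order at least $3$ are $O(n^{-3/2})$.

The same rule, truncated at a high fixed degree, applies to $\Psi=\p^\alpha F$ and to any bounded number of factors, with an error $O(n^{-A})$ in our norm. To see this, integrate by parts in $G$, condition on the relevant entries of $X'$, and Taylor expand in them. Proposition \ref{apriori} with frozen entries bounds the remainder of order $p$ by $n^{k-p/2+o(1)}$. Larger values of the entries have negligible probability and are covered by \eqref{crude}. We omit these errors below.

\subsection{Rotations}
Each factor $\p_{ij}$ or $\bar\p_{ij}$ has two \emph{slots}, holding $i$ and $j$. For $\beta=2$, the row slots of the $\p$ and the column slots of the $\bar\p$ form one class, the remaining slots form another, and slots in different classes are called \emph{dual}. For $\beta=1$ any two slots are dual.

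Let $P$ be a monomial, choose a slot holding $a$, and let $b$ be an index not occurring in $P$. Let $P'$ be obtained by putting $b$ in this slot. Then
\begin{equation}\label{rot}
\E PF=\sum_{P''}\E P''F+\sum_{l=1}^n\sum_{P_l}O(n^{-3/2})\,\E P'P_lF.
\end{equation}
Here $P''$ is obtained from $P'$ by changing $a$ to $b$ in one further slot, dual to the chosen one. The $P_l$ are $O(1)$ monomials whose edges join $l$ to $a$ or $b$.

Indeed, let $\mathcal V$ generate conjugation by rotations of the $(a,b)$ plane. If $\beta=2$, use instead the element $e_ae_b^*$ or $e_be_a^*$ of the complexified unitary Lie algebra. Then $0=P'\mathcal VF=[P',\mathcal V]F+\mathcal VP'F$, and the commutator is $\pm(P-\sum P'')$. Apply \eqref{rule} to the coefficients of $\mathcal V$ in the last term. The leading terms cancel, by invariance of the gaussian measure, and \eqref{rot} follows.

\begin{lemma}[Odd vertices]\label{odd}
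If the graph of $P$ has at least $\nu$ vertices of odd degree, then $\|PF\|\prec n^{k-\nu/2}$.
\end{lemma}

\begin{proof}
Induct on $\nu$, and then on the degree of one odd vertex $a$. In \eqref{rot}, each $P''$ has the same odd vertices and a smaller degree at $a$. Each $P'P_l$ has at least $\nu-2$ odd vertices, and at least $\nu-1$ for all but $O(1)$ values of $l$.
\end{proof}

\subsection{Invariant differential operators}
Let $Y,Y^*$ be the matrices of operators $Y_{ij}=n^{-1}\p_{ji}$ and $Y^*_{ij}=n^{-1}\bar\p_{ij}$. Invariance under $GL_n(\F)$ says that
\begin{equation}\label{gl}
\sum_l(X_{il}Y_{lj}-X_{lj}Y_{il})F=0.
\end{equation}
The next identity uses the fact that only $k$ eigenvalues are marked.

\begin{lemma}\label{HC}
Let $H$ be the differential operator $\tr(X+\theta Y)^m$, with $\theta,m$ fixed, and let $h$ be the polynomial $H1$. For $F\in\CF$, the family $(H-h)F$ is a sum of $O(1)$ terms $n^{-1/10}u(X)F'$, where $F'\in\CF$ and $u$ is a product of normalised traces $n^{-1}\tr X^j$. For $\beta=2$ the complex conjugate statement also holds.
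\end{lemma}

\begin{proof}
Let $\square=\sum_{i,j}\p_{ij}\p_{ji}$. Then $H=\exp(\frac\theta{2n}\operatorname{ad}\square)\tr X^m$, a finite sum. On invariant polynomials, $\square$ acts as the sum of the second derivatives in the eigenvalues, conjugated by the Vandermonde determinant \cite{HC}. So $H$ acts in the same way through $\sum_i(\la_i+\theta\p_{\la_i}/n)^m$. Apply this to the constant $1$ in dimension $n$, and separate $k$ of the eigenvalues. Writing $H_D$ for the operator $H$ in the variable $D$, still with the factor $1/n$, we obtain
\[
H_D\Delta(\la',D)=\Big(h(\la',D)-\sum_{i\le k}(\la_i'+\theta\p_{\la_i'}/n)^m\Big)\Delta(\la',D).
\]
For $\beta=2$ all these operators are holomorphic and commute with the antiholomorphic factor of $\Delta$.

In \eqref{Fdef}, $\square$ splits into the corresponding operators for the diagonal blocks and terms containing a derivative above the blocks. The latter integrate to zero. For a $2\times2$ block the operator is $\frac12(\p_a^2-\p_b^2+\Delta_g)$. On functions of $(a,y)$ it acts as $\frac12y^{-1}(\p_a^2-\p_y^2)y$. By duality, integration against $dg/|b|$ turns it into $\frac12(\p_a^2-\p_y^2)=\p_{a+iy}^2+\p_{a-iy}^2$ on $y>0$. The function $\tr X^m$ also splits over the blocks. Setting $\la'=\la+\sigma$, we conclude that $H-h$ acts on $F_{\la,\sigma}$ as
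\[
\sum_{i\le k}\Big[\Big(\la_i+\frac\theta n\p_{\sigma_i}-\frac\theta n\p_{\la_i}\Big)^m-\Big(\la_i+\sigma_i+\frac\theta n\p_{\sigma_i}\Big)^m\Big]+h(\la+\sigma,D)-h(\la,D).
\]

Each derivative in $H1$ carries a factor $1/n$ and creates at most one more trace. Hence $h/n$ is a polynomial with bounded coefficients in normalised traces. The last difference is therefore a polynomial with bounded coefficients in $\la$, $\sigma$ and the $n^{-1}\tr X^j$, and it vanishes at $\sigma=0$. So every term in the display contains a factor $n^{-1}\p_{\la_i}=n^{-1/10}\varrho\p_{\la_i}$ or a factor $\sigma_i$. Now apply the derivatives defining $\CF$ and set $\sigma=0$. A factor $\sigma_i$ contributes only if it is removed by $n^{-1}\p_{\sigma_i}$, which gains $1/n$.
\end{proof}

\begin{proposition}[A gain for each component]\label{comp}
In case (ii), if the graph of $\p^\alpha$ has at least $j$ components, then $\|\p^\alpha F\|\prec n^{k-j/10}$ for all $F\in\CF$.
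\end{proposition}

\begin{proof}
The case $j=0$ is Proposition \ref{apriori}. Write $\p^\alpha=PQ$, where $P$ is one component, of degree $m$. We induct on $j$ and then on $m$. Call an operator \emph{small} if it obeys the claimed bound for all $F\in\CF$. By induction, the following are small:
\begin{itemize}
\item[(a)] monomials with at least $j$ components, one of which has degree less than $m$;
\item[(b)] $n^{-1/10}$ times a monomial with at least $j-1$ components;
\item[(c)] $n^{-\tau}$ times a monomial with at least $j-1-\tau$ components, for $\tau\ge1$.
\end{itemize}

\emph{Reduction to a trace.} Apply \eqref{rot} repeatedly to the vertices of $P$, using a new index each time. The errors are averages of terms of type (b). We are left with monomials $P^\circ Q$ in which every index of $P^\circ$ is new and occupies exactly two dual slots. Average over the new indices. This gives $Q$ times a product of traces of words in $Y,Y^*$, apart from terms in which indices coincide or meet $Q$. Those terms are covered by (b) and (c). A product of two or more traces is small by (a). It remains to show that $Q\tr w(Y,Y^*)$ is small for words $w$ of length $m$.

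\emph{Expansion of a mixed trace.} Consider $Q$ composed with the trace of a word of length $m$ in $X,Y,Y^*$. Move all derivatives to the right, and keep only the terms in which at least one derivative from the word survives to act on $F$. Remove the remaining factors of $X$ by the cumulant rule. We claim that, up to small terms, the effect is to replace each $X$ by $Y^*$.

The indices of the trace form a closed walk. Suppose it meets $\tau$ components of $Q$. Contract each of these to a point, deleting its edges. The walk then spans a connected graph with $v$ vertices and $e\ge v-1$ edges, one for each unordered pair of indices that it uses outside the edges of $Q$. Each pattern of coincidences allows $O(n^{v-\tau})$ choices of indices. Each of the $e$ edges has coefficient $O(1/n)$, coming from a derivative or from the cumulant rule.

If $e=v-1$, the graph is a tree, so each edge is traversed at least twice. The surviving derivative then supplies an additional factor $1/n$, as it also does if it lies on an edge of $Q$. In all cases the coefficients sum to $O(n^{-\tau})$, and the components of $Q$ not met by the walk are unchanged. So the terms with $\tau\ge1$ are of type (c).

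For $\tau=0$, any use of a higher cumulant gains $n^{-1/2}$ and gives type (b). If only second cumulants are used, the degree lies between $1$ and $m$, and equals $m$ only when every $X$ is replaced by $Y^*$. The lower degrees are of type (a). This proves the claim.

The same count applies to $Qu(X)$, with $u$ as in Lemma \ref{HC}, since each walk now carries its own factor $1/n$. Thus $n^{-1/10}Qu(X)$ is small.

\emph{Conclusion.} Apply $Qw'(Y,Y^*)_{ji}$ to \eqref{gl}, where $w'$ has length $m-2$, and sum over $i,j$. By the claim, $Q\tr(w'(Y^*Y-YY^*))$ is small. So the letters of $w$ may be permuted freely, modulo small terms.

By Lemma \ref{HC}, $Q(H-h)$ is small. Subtracting $h$ removes exactly the terms with no surviving derivative, so the claim applies to it. The coefficient of $\theta^a$ shows that $\binom maQ\tr Y^a(Y^*)^{m-a}$ is small for $1\le a\le m$. The case $a=0$ follows by transposition if $\beta=1$, and from the conjugate identity if $\beta=2$.
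\end{proof}

\section{Reduction to the gaussian ensemble}\label{edge-sec}

We now prove Proposition \ref{edge}.

\subsection{Interpolation}
Let $X_s=sX+\sqrt{1-s^2}\,G$, and regard $\Phi(s)=\E F_{\la,0}(X_s)$ as an element of $L^1(\{\max|\la_i|\le4\})$. Define $s_0,s_1$ by $1-s_0^2=n^{-1/10}$ and $1-s_1^2=n^{-B}$. Differentiate in $s$, integrate by parts in $G$, and remove the factors of $X$ by Taylor expansion as before. With $L(s)=\sum_{p\ge3}s^pL_p$ truncated at high degree, we get
\[
\Phi^{(J)}(s)=\E\big(e^{-L(s)}\p_s^Je^{L(s)}\big)F_{\la,0}(X_s)+O(n^{-A}),\qquad 0\le s\le s_1,
\]
for any prescribed $A$. The operator is a sum of $O(1)$ products of bundles, with orders $p_1,\dots,p_j\ge3$ and $\sum p_i\ge J$.

Suppose that $o$ of the orders equal $3$, and consider the monomials with $2j-w$ distinct indices. Their coefficients have total size $O(n^{o/2-w-\sum(p_i-4)_+/2})$. Their graphs have at least $2o-2w$ odd vertices and at least $j-w$ components. Apart from the factor $n^{-\sum(p_i-4)_+/2}$, Lemma \ref{odd} bounds their contribution by $n^{k-o/2+o(1)}$. For $s\le s_0$, Proposition \ref{comp} also bounds it by $n^{k+o/2-j/10+o(1)}$. Take the geometric mean and use $\frac1{20}+\frac12(p-4)_+\ge\frac p{80}$. This gives, for every fixed $J$,
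\[
\|\Phi^{(J)}(s)\|_{L^1}\prec n^k\quad(s\le s_1),\qquad\|\Phi^{(J)}(s)\|_{L^1}\prec n^{k-J/80}\quad(s\le s_0).
\]

Taylor expansion of $\Phi^{(J)}$ about $s_0$, to order $J$, extends the second bound to $s\le s_1$, because $s_1-s_0\le n^{-1/10}$. Now expand about $0$:
\begin{equation}\label{taylor}
\Big\|\Phi(s_1)-\sum_{d<J}s_1^d\,\E\mathcal L_dF_{\la,0}(G)\Big\|_{L^1}\prec n^{k-J/80}.
\end{equation}
The exponent does not depend on $B$. The region $\max|\la_i|>4$ contributes negligibly to both terms, by the norm bound and Cauchy--Schwarz.

\subsection{Removing the signs}
For $\beta=2$, $\Phi$ is the correlation function. For $\beta=1$, apart from a unimodular function of $\la$, it counts each marked real eigenvalue $x$ with the sign $\varsigma(x)=(-1)^{\#\{\text{real eigenvalues}>x\}}$. We have
\[
1=\varsigma(x)\Big(1-2\sum_{x'>x}\varsigma(x')\Big),
\]
where the sum is over real eigenvalues. Apply this to the rightmost marked real point that has no sign. If $x'$ is not marked, mark it; there is then one unsigned point fewer. If it is marked, it loses its sign, and the unsigned point has moved to the right among the marked points.

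After boundedly many steps, an ordinary statistic with a bounded test function has become a sum of signed statistics, with bounded test functions and at most $2k$ marked points. So in both cases, for $|f|\le1$ measurable,
\begin{equation}\label{smooth}
\E F(X_{s_1})-\sum_{d<J}s_1^d\,\E\mathcal L_dF(G)\prec n^{2k-J/80}.
\end{equation}

\subsection{Removing the gaussian component}
Fix $J$ large in terms of $k,A$. Next fix $\eta=n^{-C}$ with $C$ large, and choose $B$ last. The gaussian correlation functions are bounded (Lemma \ref{cluster}). So \eqref{smooth} and Cauchy--Schwarz show that the eigenvalues of $X_{s_1}$ are $20n\eta$-separated outside an event of probability $O(n^{-2A-k})$.

Lemma \ref{lsv} shows that, for any fixed $A'$, the set of $|z|\le5$ with $\|(X-z)^{-1}\|>n^{B'}$ has expected area $O(n^{-A'})$ for a suitable $B'$. Off this set, the functions $\log|\det(X-z)|$ and $\log|\det(X_{s_1}-z)|$ differ by $O(n^{1+B'-B/2})$. Both have $L^2$ norm $O(n)$ on the disk. For large $B$ their $L^1$ distance is therefore at most $\eta^3$, with probability $1-O(n^{-2A-k})$.

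Consider a component of the union of the disks of radius $\eta$ about both spectra. There is a function supported in it, equal to $1$ at the eigenvalues it contains, with Laplacian $O(n^2\eta^{-2})$. By Green's formula, the component contains equally many eigenvalues of the two matrices, hence exactly one of each. This matches the spectra within $O(\eta)$. For $\beta=1$, conjugation symmetry shows that the matching respects $\R$ and $\C_+$.

The Lipschitz bound now gives $\E F(X)=\E F(X_{s_1})+O(n^{-A})$. Finally, for large $B$ we may replace $s_1^d$ by $1$ in \eqref{smooth}. This proves Proposition \ref{edge}.

\section{The gaussian estimates}

Call $v:\C\to\C$ \emph{moderate} if it is measurable and $v(\la)\ll(1+|\la|)^{O(1)}$; it may depend on $n$. Put
\[
m_v=\frac1n\sum_iv(\la_i(G)),\qquad S_v=n(m_v-\E m_v).
\]
The letter $u$ denotes a polynomial in $\la,\bar\la$ with bounded coefficients. If $u$ is radial, $u'$ is its derivative with respect to $|\la|^2$. We normalise $\|f\|_{L^1}=1$. The following lemma is proved in Appendix \ref{appB}.

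\begin{lemma}[Response to linear statistics]\label{resp}
Let $j\ge1$, let $v_1,\dots,v_j$ be moderate, and put $\kappa=\kappa(F(G),S_{v_1},\dots,S_{v_j})$.
\begin{itemize}
\item[(a)] If $a\ge0$ of the $v_i$ are polynomials constant on the unit circle, then $\kappa\ll n^{-a/2}$.
\item[(b)] If all the $v_i$ are polynomials, then $\kappa\ll n^{-1/2}$.
\item[(c)] If $j=1$ and $v_1=u$ is radial with $u'(1)=0$, then $\kappa\ll n^{-1}$.
\end{itemize}
Moreover $S_v/\sqrt n$ has bounded moments for each moderate $v$.
\end{lemma}

\subsection{From derivatives to traces}
For a word $w$, let $t_w=\tr w(G,G^*)-\E\tr w(G,G^*)$. Write $t_j$ when $w=(GG^*)^j$. We use the usual genus bound: a connected Wick pairing of $j$ traces with $e$ pairs leaves at most $e+2-j$ index loops. In particular, cumulants of order $j\ge2$ of the $t_w$ are $O(n^{2-j})$. Let $\mathcal H$ be the class of polynomials in the $t_w$ with bounded coefficients.

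\begin{lemma}\label{herm}
For $|\alpha|\ge1$ there is $H_\alpha\in\mathcal H$ of mean zero such that $\E\p^\alpha\Psi(G)=\E H_\alpha\Psi(G)$ for all $\Psi$ of polynomial growth that are invariant under orthogonal, respectively unitary, conjugation. If the row and column indices of $\alpha$ are disjoint, then $H_\alpha=H+n^{-1}H'$, where $H,H'\in\mathcal H$ and $H$ involves only the $t_j$.
\end{lemma}

\begin{proof}
Average $\p^\alpha$ over conjugations. The Weingarten weights for $2m$ entries of a Haar matrix are $n^{-m}(1_{\pi=\pi'}+O(1/n))$, for pairings $\pi,\pi'$ \cite{CS}. So the average is a bounded combination of products of traces of words in $Y,Y^*$. Under the disjointness hypothesis, the leading terms pair row slots with row slots, and thus involve only powers of $YY^*$.

Gaussian integration by parts replaces $(Y,Y^*)$ by $(G^*+iG'^*,G+iG')$, averaged over an independent copy $G'$ of $G$. By the genus bound, a cumulant in $G'$ of $j$ of the traces is $n^{2-j}$ times a polynomial with bounded coefficients in normalised traces of $G$. For $j\ge2$ it lies in $\mathcal H$. For $j=1$ it lies in $\mathcal H$ up to a constant, and the constant is bounded because this cumulant has mean zero. Powers of $YY^*$ produce only powers of $GG^*$.
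\end{proof}

\subsection{From traces to eigenvalues}
A \emph{remainder} is a polynomial with bounded coefficients in variables $S_u$ and $S_v/n$, in which every monomial has a factor $1/n$ or $S_v/n$.

\begin{lemma}\label{cond}
Each $S_u$ has bounded moments. There are polynomials $u_w$ such that, for $H\in\mathcal H$,
\[
\E\big(H((t_w))\mid\operatorname{spec}G\big)=\tilde H((S_{u_w}))+\text{a remainder}.
\]
The map $H\mapsto\tilde H$ is a differential operator with bounded constant coefficients. The polynomial $u_j$ belonging to $t_j$ is radial and monic of degree $j$ in $|\la|^2$, and
\begin{equation}\label{slope}
u_j'(1)=jC_j+O(n^{-1/2}),\qquad C_j=\lim n^{-1}\E\tr(GG^*)^j.
\end{equation}
\end{lemma}

\begin{proof}
Use the full Schur decomposition, with the blocks in any prescribed order. Given the spectrum, the entries above the blocks are independent gaussians of variance $1/n$. For $\beta=1$ the parameters $g$ are independent of these and of each other, with densities proportional to $e^{-2n|g|^2}/|b|$. So $n|g|^2$ has bounded moments.

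Take a cumulant of $j$ traces in the entries above the blocks. By the genus bound, it is $n^{2-j}$ times a bounded combination of normalised multiple sums over blocks, subject to order constraints. The summands are products of traces of words in a single block and its adjoint. Each such trace is the sum of a monomial $\la^a\bar\la^b$ over the eigenvalues of the block, plus a polynomial multiple of $|g|^2$.

Now take cumulants in the $g$. In a joint cumulant of $i\ge2$ of these sums, each sum must contribute a factor $|g|^2$, and at least $i-1$ block indices must be identified. Such terms are smaller by a factor $1/n$. The final answer does not depend on the order of the blocks. Averaging over the order replaces the constraints by constants, and inclusion--exclusion on the block indices gives
\begin{equation}\label{condcum}
\kappa(\tr w_1,\dots,\tr w_j\mid\operatorname{spec}G)=n^{2-j}P((m_u))+n^{1-j}P'((m_v)).
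\end{equation}
Here $P$ is fixed, $P'$ has bounded coefficients, the $u$ are monomials and the $v$ are moderate.

Expand \eqref{condcum} about the means. For $j=1$ the linear part of $P$ defines $u_w$. Since $S_v/\sqrt n$ has bounded moments, the other terms of the centred expression have bounded moments, and hence so does $S_{u_w}$. For $w=G^a(G^*)^b$ we have $u_w=\la^a\bar\la^b$ plus terms of lower degree. By induction every $S_u$ has bounded moments. It follows that the conditional mean of $t_w$ is $S_{u_w}$ plus a remainder, and that the higher conditional cumulants are bounded constants plus remainders. The moment--cumulant formula gives $\tilde H$.

For $t_j$, the polynomial $P$ is computed with $g=0$. Multiplication by a block diagonal unitary then replaces each eigenvalue by its modulus, so $u_j$ is radial. Its leading term is $|\la|^{2j}$. By Lemma \ref{cluster}, the means $\E m_u$, and hence the coefficients of $u_j$, are within $O(n^{-1/2})$ of their limits.

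To find the limiting slope, put a real number $\la$ first in the Schur form, followed by the spectrum of a gaussian matrix of size $n-1$. Then $GG^*$ becomes $W+\la^2e_1e_1^*$, where $W$ is a Wishart matrix independent of $\la$. By \eqref{condcum}, the limit of $u_j'(1)/j$ is the $(j-1)$th moment of the limiting spectral measure of $W+e_1e_1^*$ at $e_1$. The function $m(x)=\sum_{j\ge0}C_jx^{-j-1}$ satisfies $xm(1-m)=1$. The Stieltjes transform of that measure is therefore $m/(1-m)=xm-1$, and the moment is $C_j$.
\end{proof}

\subsection{Proof of Proposition \ref{gauss}}
For random variables $Z_i$,
\begin{equation}\label{covexp}
\Cov\Big(F,\prod_iZ_i\Big)=\sum_{I\ne\emptyset}\kappa(F,(Z_i)_{i\in I})\,\E\prod_{i\notin I}Z_i.
\end{equation}
The covariance of $F$ with a remainder is $O(1/n)$. This is clear for monomials with a factor $1/n$, and for terms of \eqref{covexp} in which $I$ contains some $S_v/n$. In the other terms, both the cumulant and the expectation are $O(n^{-1/2})$, by Lemma \ref{resp}. Lemmas \ref{herm}, \ref{cond} and \ref{resp}(b) now give the first claim.

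For the second claim, take $H=H((t_j))$ from Lemma \ref{herm}. The $u_j$ are radial, so by Lemma \ref{resp}(a) the terms of \eqref{covexp} with $|I|\ge2$ are $O(1/n)$. Thus
\begin{equation}\label{udef}
\E\p^\alpha F(G)=\Cov(F,S_u)+O(1/n),\qquad u=\sum_j\E(\p_j\tilde H)\,u_j.
\end{equation}
Lemma \ref{cond}, applied to $\p_jH$, gives $\E\p_j\tilde H=\E\p_jH+O(n^{-1/2})$. Since $|\alpha|\ge3$ and $t_1$ is quadratic, $\E H_\alpha t_1=0$. On the other hand, integration by parts along dilations gives
\[
\frac\beta2\Cov(H,t_1)=\sum_j\frac jn\,\E\big(\p_jH\cdot\tr(GG^*)^j\big)=\sum_jjC_j\,\E\p_jH+O(1/n).
\]
The left side is $O(1/n)$, so \eqref{slope} yields $u'(1)=O(n^{-1/2})$. Apply Lemma \ref{resp}(c) to $u-u'(1)|\la|^2$ and Lemma \ref{resp}(a) to the rest. The covariance in \eqref{udef} is $O(1/n)$, as required.

\subsection{Proof of Theorem \ref{opt}}
Choose a bounded function $\phi$ that is orthogonal, for the standard gaussian measure on $\R$, to $1,x,\dots,x^{2q+1}$ but not to $x^{2q+2}$. Take the law with relative density $1+\delta\phi$, for a small fixed $\delta>0$. Use it for the entries if $\beta=1$, and, divided by $\sqrt2$, for their independent real and imaginary parts if $\beta=2$.

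Let $\p^\alpha=\p_{12}^{q+1}\bar\p_{12}^{q+1}$ and define $u$ by \eqref{udef}. The nonzero constant $\p^\alpha t_{q+1}$ equals $\sum_j\E(\p_jH)\Cov(t_j,t_{q+1})+O(1/n)$. So $u$ stays away from the constants. Polynomial linear statistics of $G$ are asymptotically jointly gaussian, with positive variance for nonconstant real radial polynomials \cite{RiV,CES3}. Their moments are bounded, so gaussian integration by parts in the limit gives
\[
\E\p^\alpha S_u=\Cov(\tilde H,S_u)+o(1)=\E S_u^2+o(1)\gg1.
\]

Apply Proposition \ref{edge} to $\sum_iu(\la_i(X))$, cut off smoothly between $|\la|=3$ and $|\la|=4$. Every derivative of this statistic has gaussian expectation $O(1)$, by Lemma \ref{herm} and Cauchy--Schwarz. Only bundles of order at least $2q+2$ occur. By \eqref{weight}, a single off-diagonal bundle of order $2q+2$ contributes $\gg\delta n^{1-q}$ in absolute value. (For $\beta=2$, its monomials with unequal numbers of $\p$ and $\bar\p$ contribute zero, by phase invariance.) All other terms are $o(n^{1-q})$, except that for $q=1$ several disjoint bundles of order $4$ contribute $O(\delta^2)$.

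For small $\delta$, the two expectations thus differ by $\gg n^{1-q}$. In the variable $\sqrt n\la$, a smooth partition of unity splits the test function into $O(n)$ pieces supported in unit disks. One of them has the required property.

\appendix

\section{Spectral properties of invariant subspaces}\label{appA}

We prove Proposition \ref{good}. We may assume $\|X\|\le3$ and $\|T\|\le4$. Frozen entries do not affect \eqref{quad}.

\subsection{Delocalisation}
Let $\ell=\lfloor n^\eps\rfloor$, $\eps_0=\ell/n$, $\delta=n^{-2k-1}$ and $S=X\otimes1-1\otimes T$ on $\C^n\otimes\C^k$. After transposing $T$, the frame $V$ is an approximate null vector of $S$.

Delete $\ell$ rows of $X-z$. By \eqref{quad}, each remaining row is at distance at least $n^{-1/2}$ from the span of the others. (Add the relevant coordinate vector to the span, to remove the shift.) The negative second moment identity then shows that $X-z$ has at most $\ell$ singular values below $1/(2n)$. By a net argument this holds for all $|z|\le4$. Triangularising $T$, we see that $S$ has at most $k\ell$ singular values below $cn^{-k}$. Hence $\tr\delta(SS^*+\delta)^{-1}\ll\ell$.

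We regularise by a $k\times k$ matrix. Let $N_0>0$ minimise the coercive function $\log\det(SS^*+1\otimes N_0+\delta)-\ell\log\det N_0$. Put
\[
N=N_0+\delta,\qquad\Gamma=(SS^*+N)^{-1},\qquad P=(1+S^*N^{-1}S)^{-1},\qquad b=\frac1n\sum_j\Gamma_{jj},
\]
where the $\Gamma_{jj}$ are $k\times k$ blocks. The critical point equation is $b=\eps_0N_0^{-1}$. Since $\Gamma\ge(C+N)^{-1}$, we get $N\ll\eps_0$ and $b\ge\eps_0N^{-1}\gg1$. Also $\tr P=\tr N\Gamma=k\ell+\delta\tr\Gamma\ll\ell$.

The matrices $\Gamma,P$ are the diagonal blocks of the inverse of $\left(\begin{smallmatrix}N&S\\-S^*&1\end{smallmatrix}\right)$. Let $x,y$ be row and column $j$ of $X$ without the diagonal entry, and let primes denote deletion of the index $j$. Schur's formula gives
\begin{align*}
P_{jj}^{-1}&=1+b_j+E_j^*(N+a_j)^{-1}E_j,\\
\Gamma_{jj}^{-1}&=N+a_j+E_j(1+b_j)^{-1}E_j^*,
\end{align*}
with $a_j=xP'x^*$, $b_j=y^*\Gamma'y$ and $E_j=X_{jj}-T-xS'^*\Gamma'y$.

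Deleting an index changes the contractions $P$ and $N^{1/2}\Gamma N^{1/2}$ by matrices of rank $O(1)$. Thus $\tr P'\ll\ell$ and $b'=(1+o(1))b$. It follows that
\[
\|b'^{-1/2}\Gamma'b'^{-1/2}\|_{\rm HS}^2\ll n/\eps_0,\qquad\|S'^*\Gamma'b'^{-1/2}\|_{\rm HS}^2\ll n.
\]
The bounds \eqref{quad} hold simultaneously for all $T$ and all $\delta\le N\le1$, by a net of polynomial size. With $\Lambda=\eps_0b$ they give
\[
a_j\ll\eps_0,\qquad b_j\gg b,\qquad(E_j+T)^*(E_j+T)\le\Lambda.
\]
Consequently $\eps_0P_{jj}^{-1}\gg\Lambda+T^*T$ and $\Gamma_{jj}^{-1}\ll\eps_0(1+T\Lambda^{-1}T^*)$.

Inverting the second inequality and averaging over $j$ gives $\Lambda^{-1}\ll1+T\Lambda^{-1}T^*$. The same inequality then holds for $\Lambda_1=(1+\Lambda^{-1})^{-1}$, so
\[
\det(\Lambda_1+T^*T)=\det\Lambda_1\,\det(1+T\Lambda_1^{-1}T^*)\gg1.
\]
The matrix on the left is bounded, hence bounded below. As $\Lambda\ge\Lambda_1$, we obtain $P_{jj}\ll\eps_0$. A unit vector $v$ with $|Sv|^2\le\delta$ has $v^*P^{-1}v\le2$, that is, $vv^*\le2P$. So $|v_j|^2\ll\eps_0$, which proves the delocalisation.

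\subsection{Absence of arithmetic structure}
Put $w_{ij}=(1-|\phi_{ij}|^2)^{1/2}$. This function is subadditive and Lipschitz, since it is a multiple of the $L^2$ norm of $1-e^{\sqrt{-1}\Re(u(\xi-\xi'))}$ for independent copies $\xi,\xi'$ of the entry. For unfrozen entries, $w_{ij}(u)\gg|u|$ when $|u|\le c$. Hence, for small $\delta$, the set $\{w_{ij}\le\delta\}$ meets each ball of radius $c/2$ in a set of diameter $O(\delta)$.

Suppose that a delocalised, approximately invariant $V$ violates \eqref{unstr}. Take a violating pair $(i,\theta)$ with $|\theta|$ minimal, and let $R\le|\theta|<2R$ be dyadic. Delocalisation forces $R\gg n^{1/2-\eps}$. Put $\delta=n^{-1/4}$ and $\eta=\delta\sqrt n/R$. Round $V$ to a matrix $V'$ on the grid of mesh $\delta/R$, and round $T,\theta$ to high polynomial precision. There are $n^{O(1)}$ choices of $i,R$ and the rounded $T',\theta'$. We have $\|V-V'\|_{\rm HS}\ll\eta$ and $\|XV'-V'T'\|_{\rm HS}\ll\eta$.

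Each row of $V'$ has at most $(Cn^\eps/\eta)^{\beta k}$ possible values. For all but $\eps n$ indices $j$ we have $w_{ij}(V_j'\theta')\ll\delta$. Since $Rn^{-1/2+\eps}\gg1$, this leaves a fraction $O(\delta)$ of the values. So there are at most $C^n(n^\eps/\eta)^{\beta kn}\delta^{(1-\eps)n}$ possible $V'$.

By minimality and the Lipschitz bound, each such $V'$ obeys \eqref{unstr}, with right side $n^\eps/2$, at all frequencies of size between $n^\eps$ and $1/\eta<R$. By Esseen's inequality, each row of $\sqrt nXV'$ lies in a given ball of radius $O(\eta)$ with probability $O((n^\eps\eta)^{\beta k})$. Approximate invariance requires this of at least $(1-\eps)n$ rows. The total probability is therefore at most
\[
C^n\,n^{2\beta k\eps n}\,\eta^{-\beta k\eps n}\,\delta^{(1-\eps)n}.
\]
As $\eta\ge n^{-B}$, this is negligible when $\eps$ is small in terms of $k,B$. Proposition \ref{good} follows.

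\begin{lemma}[Least singular value]\label{lsv}
For each fixed $A$ there is a fixed $B'$ with the following property. If $\sqrt nX$ is admissible, $|z|\le5$ and $|\Im z|\ge n^{-A}$, then $\|(X-z)^{-1}\|\le n^{B'}$ with probability $1-O(n^{-A})$.
\end{lemma}

\begin{proof}
Let $v^{(i)}$ be a unit vector annihilated by the rows of $X-z$ other than row $i$, chosen as a function of those rows. If the bound fails, pairing with the last left singular vector shows that $|(X-z)v^{(i)}|\le n^{1/2-B'}$ for some $i$.

For $\beta=2$ take $V=v^{(i)}$. For $\beta=1$ orthonormalise $(\Re v^{(i)},\Im v^{(i)})$. The approximate eigenvalue equation shows that this pair has least singular value $\gg|\Im z|$. In either case $\|XV-VT\|\ll n^{A+1/2-B'}$, where $V,T$ are independent of row $i$. For large $B'$, Proposition \ref{good} with $B=A+2$ allows us to assume that $V$ is good. Esseen's inequality then bounds the probability that row $i$ satisfies this relation by $O(n^{\eps-A-2})$. Sum over $i$.
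\end{proof}

\section{Asymptotics for the gaussian ensembles}\label{appB}

Here points are eigenvalues of $\sqrt nG$, taken in $\R\cup\C_+$ if $\beta=1$. To a point $z$ we attach $s=|z|-\sqrt n$ and $\theta=\arg z$. For $\beta=1$ we truncate $\theta$ to $[n^{-1/2},\pi-n^{-1/2}]$ and put $y=\sqrt n\sin\theta$ and $\tau=\log\tan(\theta/2)$. For $\beta=2$ we put $y=\sqrt n$ and $\tau=0$. For two points let
\[
d=\sqrt n\,|e^{i\theta}-e^{i\theta'}|,\qquad\bar K(z,z')=\frac1{1+d}+\frac1{\sqrt{yy'}}.
\]
Note that $\bar K(z,z')y'^{-1/2}\ll y^{-1/2}$. For $\beta=1$ we also have $d=2\sqrt{yy'}\sinh(|\tau-\tau'|/2)$. Let $\rho^T$ denote the truncated (connected) correlation functions, and $\rho^T_\infty$ their limits at fixed points as $n\to\infty$.

\begin{lemma}[Cluster bound]\label{cluster}
For fixed $m$,
\begin{equation}\label{cl}
\rho^T(z_1,\dots,z_m)\ll e^{-c\diam(z)^2-c\max(s_i)_+^2}+e^{-c\max s_i^2-\diam(\tau)}\sum\prod\bar K,
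\end{equation}
where the sum is over cycles through the $m$ points and the product is over their edges. If all $s_i\le-s_0\le0$, then $\rho^T=\rho^T_\infty+O(e^{-cs_0^2})$. The function $\rho^T_\infty$ is $O(e^{-c\diam(z)^2})$ and is invariant under translations by $\F$. On $\C_+^m$ its real and complex versions differ by $O(e^{-c\diam(z)^2}/(1+\Im z_1))$, and by $O((1+\Im z_1)^{-2})$ if $m=1$.
\end{lemma}

\begin{proof}
Let $e_M(\zeta)=\sum_{j\le M}\zeta^j/j!$. For $\beta=2$ the correlation functions are determinants of $\pi^{-1}e^{-(|z|^2+|z'|^2)/2}e_{n-1}(z\bar z')$ \cite{Gin}.

For $\beta=1$ they are Pfaffians in which each point has two legs. These are $(\bar z,z)$, with a factor $i$, for $z\in\C_+$, and $(\hat x,x)$ for $x\in\R$. With $\upsilon(z)=|e^{-z^2/2}|\operatorname{erfc}(\sqrt2|\Im z|)^{1/2}$, the antisymmetric kernel is
\begin{gather*}
K(z,z')=(2\pi)^{-1/2}(z-z')\,e_{n-2}(zz')\,\upsilon(z)\upsilon(z'),\\
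K(\hat x,z)=\frac{\upsilon(z)}{\sqrt{2\pi}}-\int_0^xK(t,z)\,dt,\qquad
K(\hat x,\hat x')=\frac{\sgn(x'-x)}2-\int_x^{x'}K(\hat x,t)\,dt.
\end{gather*}
For even $n$ see \cite{BoS,SW}. For odd $n$ one sends a real eigenvalue of the ensemble of size $n+1$ to infinity \cite{FM}. The resulting Schur complement replaces $e_{n-1}$ by $e_{n-2}$ and does not change $K(\hat0,\cdot)$, so the formulae are the same.

Replacing $e_M$ by the exponential gives the limiting kernels, which are $O(e^{-c|z-z'|^2})$. The claims about $\rho^T_\infty$ follow from the asymptotics of $\operatorname{erfc}$. The comparison with $\rho^T$ follows from the Poisson tail bound
\[
e_{n-2}(\zeta)-1_{|\zeta|<n}e^\zeta\ll e^{|\zeta|-c\bar s^2},\qquad\bar s=\sqrt{|\zeta|}-\sqrt n.
\]
If $d_\zeta=\sqrt n\,|1-\zeta/|\zeta||\ge1$, we have more precisely
\begin{equation}\label{en}
e_{n-2}(\zeta)-1_{|\zeta|<n}e^\zeta=\frac{\zeta^{n-1}}{(n-2)!\,(\zeta-n)}+O\big(d_\zeta^{-3}e^{|\zeta|-c\bar s^2}\big).
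\end{equation}
To prove this we may assume $|\bar s|\le n^{1/10}$. Take the sum itself if $|\zeta|\ge n$, and the complementary tail otherwise. Subtract the geometric series that agrees with it in the two terms nearest the cut, and sum by parts three times. The initial second difference of the remaining amplitudes, and the $\ell^1$ norm of their third differences, are $O(n^{-3/2}e^{|\zeta|-c\bar s^2})$. The geometric series gives the main term.

We claim that
\begin{equation}\label{split}
\begin{gathered}
K=\sgn(\tau-\tau')\psi\psi'+K^\circ,\qquad\psi\ll y^{-1/2}e^{-cs^2},\\
K^\circ\ll e^{-c|z-z'|^2-cs_+^2}+e^{-c(s^2+s'^2)-|\tau-\tau'|}\bar K,
\end{gathered}
\end{equation}
where $\psi,\psi'$ are the values at the two legs of a single function. For $\beta=2$ this follows from \eqref{en}, with $\psi=0$. For $\beta=1$ take $\psi(z)=(\sqrt{2\pi n}\,(n-2)!)^{-1/2}z^{n-1}\upsilon(z)$, and use $\upsilon(z)\ll e^{-|z|^2/2}(1+|\Im z|)^{-1/2}$. Powers of $s,s'$ are absorbed by the gaussian factors, and we suppress both. The case $d\ll1$ follows from the tail bound. The error in \eqref{en} contributes $O(\bar K/(1+d)^2)$. For $\tau<\tau'$ we use
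\begin{equation}\label{frac}
\frac{\sqrt n(z-z')}{zz'-n}=-1+\frac{(z-\sqrt n)(z'+\sqrt n)}{zz'-n},
\end{equation}
whose last term contributes $O(e^{-|\tau-\tau'|/2}/(1+d))$. Both errors are $O(e^{-|\tau-\tau'|}\bar K)$, by the formula for $d$.

For the hatted legs, integrate these estimates from the origin, with $\psi(\hat x)=-\int_0^x\psi$. The term $e^\zeta$ integrates explicitly. For instance, together with $\upsilon(z)/\sqrt{2\pi}$ it contributes $(2\pi)^{-1/2}\upsilon(z)e^{x_*z-x_*^2/2}$ to $K(\hat x,z)$, where $x_*$ is $x$ truncated to $|x_*z|\le n$. Hatted legs do not decay outside the disk. We therefore multiply the legs $\hat x$ and $x$ by $e^{-c's_+^2}$ and $e^{c's_+^2}$, with $c'$ small. This preserves the Pfaffian and completes the proof of \eqref{split}.

The function $\rho^T$ is a sum over cycles of products of kernel entries. Expand it using \eqref{split}. For each gap between consecutive values of $\tau$, introduce a variable multiplying all entries of $K^\circ$ that cross the gap. If one of these variables is zero, the block of the kernel across that gap has rank at most one. Every Pfaffian then factorises across the gap, so $\rho^T=0$. Hence we may keep only the terms in which every gap is crossed by an entry of $K^\circ$.

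If every edge of such a term takes the first bound for $K^\circ$, we get the first term of \eqref{cl}. Otherwise we gain $e^{-c\max s_i^2}$ and may assume $\max|s_i|\le n^{1/10}$. In that range $e^{-c|z-z'|^2}\ll e^{-|\tau-\tau'|}\bar K$. The entries of $K^\circ$ thus supply the factor $e^{-\diam(\tau)}$, and we get the second term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{resp}]
We first show that the integral of \eqref{cl} over any subset of $z_2,\dots,z_m$ is $O(e^{-c(s_1)_+^2})$. Only the second term needs attention. Integrating out the $s_i$ leaves integrals in the variables $\sqrt n\theta_i$. Cycles using only $1/(1+d)$ are bounded by Young's inequality, since $1/(1+|x|)$ lies in $L^p(\R)$ for all $p>1$.

If a cycle has an edge $(yy')^{-1/2}$, restrict to $\diam(\tau)\le R$ and work from both ends of this edge towards $z_1$. At each step, $\bar K$ maps $y'^{-1/2}$ to $O((1+R+|\log y_1|)y^{-1/2})$. The result is at most $(2+R+|\log y_1|)^{O(1)}/y_1$, and its sum against $e^{-R}$ is bounded. This proves the assertion. Integrating over $z_1$ as well shows that the cumulants of $S_v$ are $O(n)$, which gives the last claim of the lemma.

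The cumulant $\kappa$ is the mixed derivative at zero of $\E F$ under the formal tilt $\exp(\sum\vartheta_iS_{v_i})$. Write the correlation function as a sum of products of truncated functions $\rho^T(z_B)$. A derivative of one factor has the form
\begin{equation}\label{der}
\int\prod_iv_i(w_i/\sqrt n)\ \mathcal C(z_B;dw).
\end{equation}
Here $\mathcal C$ is a finite sum of measures. Each identifies some of the $w_i$ with one another or with points of $z_B$, and has density $\rho^T$ in the remaining points. (For $\beta=1$, points of $\C_+$ count twice and the $v_i$ are symmetrised.) Adding a constant to $v_i$ does not change $S_{v_i}$, so we may subtract its value at a point $z_1$ of $z_B$.

(a) If $v_i$ is a polynomial constant on the circle, then
\[
v_i(w/\sqrt n)-v_i(z_1/\sqrt n)\ll n^{-1/2}\big(1+\max s_+\big)^{O(1)}\min\big(|w-z_1|,\max|s|\big).
\]
Each term of \eqref{cl} absorbs one of the two expressions in the minimum. This proves (a).

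(c) Now $u(w/\sqrt n)-u(z_1/\sqrt n)\ll n^{-1}(1+\max|s|)^{O(1)}$. This settles the case $s_1\ge0$, and also the region $\diam\ge|s_1|/2$ when $s_1<0$. In the remaining region we replace $\rho^T$ by $\rho^T_\infty$. Taylor expansion then shows that \eqref{der} equals
\[
n^{-1/2}\nabla u(z_1/\sqrt n)\cdot\int(w-z_1)\,\mathcal C_\infty(z_B;dw)+O(1/n).
\]
Tilting the gaussian ensemble by the real part of a multiple of the trace translates its spectrum. So the component of the last integral along $\F$ is a derivative of $\rho^T_\infty(z_B)$ under translation, and vanishes. For $\beta=1$, comparison with the complex limit shows that the vertical component is $O(1/(1+\Im z_1))$. Its coefficient is $O(\Im z_1/n)$ because $u$ is radial. This proves (c).

(b) Every polynomial is a harmonic polynomial plus a multiple of $1-|\la|^2$. By (a) and Newton's identities, it suffices to show that $F$ has covariance $O(n^{-1/2})$ with any fixed product of elementary symmetric functions of the eigenvalues of $G$ and their conjugates.

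Take $\beta=1$, and put $\Pi=\prod_{i=1}^{2m}\det(1-\sqrt nG/\zeta_i)$. The $\zeta_i/\sqrt n$ range over circles about the origin with distinct fixed radii at least $10$. By the joint eigenvalue density \cite{Ed}, weighting by $\Pi$ amounts to conditioning the ensemble of size $n+2m$ to have eigenvalues at the $\zeta_i$. This holds first for conjugate pairs, and then for all $\zeta$ as a polynomial identity. Thus
\[
\E F\Pi=\E\Pi\int f(z)\,\frac{\operatorname{Pf}K(z\cup\zeta)}{\operatorname{Pf}K(\zeta)}\,dz,
\]
where $K$ is the kernel of size $n'=n+2m$ and each $\zeta_i$ has one leg.

Divide the leg $\zeta_i$ by $\psi(\zeta_i)$. Here $e_{n'-2}$ is given by the main term of \eqref{en} with relative error $O(1/n)$, whenever its argument has modulus at least $2n$. Schur's Pfaffian identity gives
\[
\operatorname{Pf}K(\zeta)=(1+o(1))\prod_{i<j}\frac{\sqrt{n'}(\zeta_i-\zeta_j)}{\zeta_i\zeta_j-n'},
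\]
which is bounded above and below. The same formula shows that $\E\Pi$ is a constant times $(1+o(1))\prod_{i<j}(1-n'/(\zeta_i\zeta_j))^{-1}$. Its mean over the circles is $1$, so $\E\Pi=O(1)$. By \eqref{frac} and its reflection,
\[
K(z,\zeta_i)=\sgn(\tau)\psi(z)+O(y^{-1/2}e^{-|\tau|-cs^2});
\]
for $|z|\le\sqrt n/5$ both $K(z,\zeta_i)$ and $\psi(z)$ are exponentially small.

Regard $\zeta$ as a single vertex at $\tau=0$ with $2m$ legs. The gap argument of Lemma \ref{cluster} applies to each truncated function containing $\zeta$ and some point $z_1$. It gives a factor $e^{-\diam(\tau)}\ll y_1/\sqrt n$. The two paths from $z_1$ to $\zeta$ each give a factor $O(y_1^{-1/2})$. So these truncated functions are $O(n^{-1/2})$, and
\[
\E F\Pi=\E\Pi\int f\,d\rho_{n'}+O(n^{-1/2}).
\]
Averaging over the circles shows that the last integral is $\E F+O(n^{-1/2})$. Hence $\Cov(F,\Pi)=O(n^{-1/2})$, and Cauchy's formula extracts the required coefficients.

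For $\beta=2$, use $m$ determinants and $m$ conjugate determinants, take $n'=n+m$, and replace Schur's identity by Cauchy's determinant. The normalised entries $K(z,\zeta_i)$ are $O(n^{-1/4})$, which gives the same conclusion directly.
\end{proof}

\end{document}
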